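# Vanishing Frobenius traces of generic abelian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a genus two analogue of Elkies's theorem: a Zariski dense set of abelian surfaces over $\mathbb Q$ with geometric endomorphism ring $\mathbb Z$ have Frobenius trace zero at infinitely many primes. There are at least $\exp(c\sqrt{\log\log x})$ such primes up to $x$. We prove the same bound for the supersingular primes of every elliptic curve over $\mathbb Q$, where the best previous bound was $\log\log x$, even under GRH. All results are unconditional.

## 1. Introduction

Let $A/\mathbb Q$ be an abelian variety of dimension $g$. For a prime $p$ of good reduction, let $\pi_p$ be the Frobenius endomorphism and $a_p$ its trace. Put
$$\pi_A(x,t)=\#\{p\le x: a_p=t\}.$$
Call $A$ *generic* if its adelic Galois image is open in $\mathrm{GSp}_{2g}(\hat{\mathbb Z})$. For $g\le2$ this is equivalent to $\operatorname{End}(A_{\overline{\mathbb Q}})=\mathbb Z$, by Serre [Se2]. The heuristics of Lang and Trotter [LT], extended in [CDSS], suggest that $\pi_A(x,t)$ then has order $\sqrt x/\log x$, barring congruence obstructions.

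### Previous results

Cojocaru and Wang [CW] proved upper bounds under GRH. For generic surfaces they obtained $\pi_A(x,0)\ll x^{10/11}(\log x)^{-9/11}$. Much less is known about lower bounds.

For $g=1$, Elkies [E1] proved that $\pi_A(x,0)\to\infty$. Elkies and Murty obtained $\pi_A(x,0)\gg\log\log x$ under GRH (see [E3]). Unconditionally, Fouvry and Murty [FM] obtained $\log_3x/(\log_4x)^{1+\varepsilon}$ for all large $x$, where $\log_k$ is the iterated logarithm, and $\gg\log\log x$ for arbitrarily large $x$. See [Wa] for a recent account.

For $g=2$, Elkies's method has been extended to some one-parameter families with extra endomorphisms, for instance in [BG]. Arithmetic intersection theory gives infinitely many primes of geometrically non-simple reduction [Ch, ST, SSTT], but it does not determine the trace. To my knowledge, no generic $A$ with $g\ge2$ was known for which $\pi_A(x,t)$ is unbounded for any $t$.

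### New results

Write
$$\mathcal L(x)=\exp\big(c\sqrt{\log\log x}\big),$$
where $c>0$ is a sufficiently small absolute constant. We abbreviate "principally polarized abelian surface" to PPAS. Semistable reduction includes good reduction.

**Theorem 1.** *Let $A/\mathbb Q$ be a PPAS that is semistable at $3$ and has $(\mathbb Z/3)^2\subset A(\mathbb Q)$. Then $\pi_A(x,0)\ge\mathcal L(x)$ for all large $x$.*

*The generic surfaces satisfying these hypotheses are Zariski dense in the moduli space $\mathcal A_2$. One of them is the Jacobian of*
$$C:\ y^2=13x^6-36x^5+76x^4-70x^3+52x^2+5.$$
*In particular, $\#C(\mathbb F_p)=p+1$ for infinitely many primes $p$.*

Theorem 1 comes from a result with no torsion hypothesis. Call an abelian surface over $\mathbb F_q$ *exceptional* if some power $\pi^k$ of its Frobenius has characteristic polynomial $(X^2-q^k)^2$. Exceptional surfaces are supersingular. Call a prime $p$ *admissible* for $A$ if, over some extension of $\mathbb Q_p$ of odd degree, $A$ is semistable and does not have exceptional good reduction.

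**Theorem 2.** *Let $A/\mathbb Q$ be a PPAS for which every prime is admissible, and let $x$ be large.*

*(a) There are at least $\mathcal L(x)$ primes $p\le x$ such that $\operatorname{tr}\pi_p^k=0$ for some $k\in\{1,2,3\}$. At these primes the reduction of $A$ is geometrically isogenous to the square of an elliptic curve.*

*(b) If $A$ is the Jacobian of $y^2=f(x)$, where $f$ is a sextic without real roots, then $\pi_A(x,0)\ge\mathcal L(x)$.*

Thus every semistable PPAS over $\mathbb Q$ either has a supersingular prime or is geometrically isogenous to the square of an elliptic curve modulo infinitely many primes.

**Theorem 3.** *For every elliptic curve $E/\mathbb Q$ we have $\pi_E(x,0)\ge\mathcal L(x)$ for all large $x$. Moreover, for every $\varepsilon>0$ there are arbitrarily large $x$ with $\pi_E(x,0)\ge(\log x)^{1-\varepsilon}$.*

The function $\mathcal L(x)$ grows faster than every power of $\log\log x$, but it is far below the conjectured order. I have not been able to remove the admissibility hypothesis, and the method says nothing about $t\ne0$.

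### Method

The trace vanishes when the reduction is a product of two elliptic curves that Frobenius interchanges. The theorem of Poonen and Stoll [PS] on the parity of the Tate–Shafarevich group gives a reciprocity law for this interchange. We sum that law over a Hecke correspondence of level $n$ and compute the local terms.

As in Elkies's work [E1, E2], the real place forces some prime to contribute. A good prime can contribute only if a *binary* quadratic form attached to it represents a fixed multiple of $n^2$, primitively at the primes dividing $n$. One inert prime factor of $n$ therefore rules that prime out. So $O(\log k)$ prime factors rule out $k$ primes, and this gives the quantitative bounds.

## 2. A counting principle

For $\rho>0$ put
$$N_\rho(n)=\#\{a\mid n: a^2>\rho n\}.$$
If $n>1$ is squarefree and has no divisor $a$ with $a^2=\rho n$, then $N_\rho(n)\equiv N_{1/\rho}(n)\pmod 2$.

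Fix positive integers $h,M$ with $2h\mid M$, and a finite nonempty set $R\subset(1,\infty)$. A *form* means a positive definite integral binary quadratic form. A form $Q$ *captures* $n$ if $Q(w)=hn^2$ for some vector $w$ that is not divisible by any prime factor of $n$.

**Proposition 4.** *Let $\mathcal P$ be a set of primes, with at most two forms attached to each. Suppose that:*

> $(*)$ *If $n>1$ is squarefree, prime to $M$, has no prime factor in $\mathcal P$, and $\sum_{\rho\in R}N_\rho(n)$ is odd, then $n$ is captured by a form attached to some $p\in\mathcal P$ with $\log p\ll n^5$.*

*Then $\mathcal P$ contains at least $2\mathcal L(x)$ primes $p\le x$, for all large $x$.*

We use three observations.

**(A) Odd sums.** Let $\theta_2=\max R$. Choose $\theta_1<\theta_2$ larger than $1$, than $\theta_2/9$, and than the other elements of $R$. *If $m>1$ is odd and squarefree and $q\in(\theta_1m,\theta_2m)$ is prime, then $\sum_{\rho\in R} N_\rho(mq)$ is odd.*

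Indeed, the divisors of $m$ are never counted. A divisor $aq$ with $a\mid m$ is counted for every $\rho$, except when $a=1$ and $\rho=\theta_2$. The sum is therefore $\#R\cdot2^{\omega(m)}-1$.

**(B) Inert primes.** *There is an absolute constant $C_0$ with the following property. Let $Y$ be large, let $S$ be a set of at most $\sqrt Y$ primes, and let $-D_1,\dots,-D_r$ be discriminants with $0<D_i\le4Y$. Then there is a squarefree $m>1$ with at most $1+\frac52\log (r+1)$ prime factors, all in $(Y,Y^{C_0}]\setminus S$, such that each $-D_i$ is a non-residue modulo some prime factor of $m$.*

For $\chi=(-D_i/\cdot)$ and $\sigma>1$ we have the standard bound $-L'/L(\sigma,\chi)\le O(\log Y)$. Hence, uniformly in $C_0>1$,
$$\sum_{Y<\ell\le Y^{C_0}}\frac{\chi(\ell)}\ell=\log\frac{L(1+1/(C_0\log Y),\chi)}{L(1+1/\log Y,\chi)}+O(1)\le O(1).$$
Give each prime $\ell\in(Y,Y^{C_0}]\setminus S$ the weight $1/\ell$. The total weight is $\log C_0+o(1)$. If $C_0$ is large, the primes with $\chi(\ell)=-1$ carry at least a third of it. Some prime therefore deals with at least a third of the remaining discriminants, and we repeat.

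**(C) Large discriminants.** *Let $Q=c_QQ_0$, with $Q_0$ primitive of discriminant $-D$, and fix $m$. The number of squarefree $n=mu$, with $u\le U$ and $n$ prime to $2h\operatorname{disc}Q$, that are captured by $Q$ is*
$$\ll_h 2^{\omega(m)+\omega(D)}\big(1+U/\sqrt D\big).$$

If there is such an $n$, then $c_Q\mid h$. The vector $w$ gives an invertible ideal of norm $(h/c_Q)n^2$ in a fixed class of the order of discriminant $-D$. No prime factor of $n$ divides this ideal. It therefore equals $\mathfrak b\mathfrak u^2$, where $\mathfrak u$ is primitive of norm $u$ and there are $O_h(2^{\omega(m)})$ choices for $\mathfrak b$.

Given $\mathfrak b$, genus theory leaves $O(2^{\omega(D)})$ classes for $\mathfrak u$. Each class contains $O(1+U/\sqrt D)$ primitive ideals of norm at most $U$, as one sees by counting primitive vectors for its reduced form.

*Proof of Proposition 4.* Let $k$ be large and put $x=\exp\exp(C_1\log^2k)$, with $C_1$ a large absolute constant. It suffices to show that $\mathcal P$ has more than $k$ elements up to $x$. Suppose not, and consider the at most $2k$ forms attached to these elements.

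Call such a form *huge* if $|\operatorname{disc}Q|>e^k$. Let $S$ consist of the elements of $\mathcal P$ up to $x$, the prime factors of $M$, and the prime factors of the discriminants of the forms that are not huge. Then $\#S\ll k^2$.

Put $Y=k^{15}$. Call a form *small* if it is not huge and has $D\le Y$, in the notation of (C). Applying (B) to the small forms gives $m$ with
$$m>Y,\qquad 2^{\omega(m)}\le k^3,\qquad \log m\ll\log^2k.$$

There are $\gg m/\log^2k$ primes $q\in(\theta_1m,\theta_2m)$ outside $S$. By (A), $(*)$ and the choice of $C_1$, each $mq$ is captured by one of our forms. A small form captures none of them, because it is anisotropic modulo a prime factor of $m$.

Suppose that $Q$ captures both $mq$ and $mq'$, with $q\ne q'$, by vectors $w$ and $w'$. These vectors are independent, since otherwise $q'w=\pm qw'$ and $q\mid w$. Hence
$$|\operatorname{disc}Q|\le4Q(w)Q(w')\ll m^8.$$
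(Compare Kaneko [Ka].) So $Q$ is not huge, and $Y<D\ll m^8$. By (C) and the bound $2^{\omega(D)}\ll D^{1/12}$, the number of $mq$ that $Q$ captures is
$$\ll k^3\big(m^{2/3}+mY^{-5/12}\big)\ll k^3mY^{-1/3}=m/k^2.$$
Thus only $O(m/k)$ of the numbers $mq$ are captured in all. This is a contradiction. ∎

## 3. Elliptic curves: proof of Theorem 3

If $E$ has complex multiplication, its supersingular primes have density $1/2$. Assume it does not, and put $j=j(E)$. Let $\Sigma$ consist of $2$, $3$, the bad primes, and the primes at which $j$ or $j-1728$ is not a unit.

Ordinary primes have density one [Se1], so we can fix an ordinary prime $d\equiv-1\pmod{8\prod_{p\in\Sigma}p}$. All primes of $\Sigma$ split in $\mathbb Q(\sqrt{-d})$. Put $h=d$ if $j<1728$ and $h=4d$ if $j>1728$, and let $M=2h$.

Let $\mathcal P$ be the set of supersingular primes outside $\Sigma$. To $p\in\mathcal P$ attach the degree form on
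$$L_p=\{w\in\mathcal O:\pi_pw=-w\pi_p\},\qquad \mathcal O=\operatorname{End}(E_{\overline{\mathbb F}_p}).$$
This is the orthogonal complement of $\mathcal O\cap\mathbb Q(\pi_p)$. The maximal order $\mathcal O$ is unimodular away from $p$. At $p$ it is $\mathbb Z_p[\pi_p]\perp\mathbb Z_p[\pi_p]\iota$ for a unit $\iota$. So $L_p$ has rank two and discriminant $-p$ or $-4p$.

We verify $(*)$. Let $n>1$ be squarefree, prime to $M$, with no prime factor in $\mathcal P$. Let $H_n$ be the class polynomial of discriminant $-hn^2$, and put $z=H_n(j)\in\mathbb Q^\times$. Following Elkies, we apply the product formula to the Hilbert symbols $(z,-d)_v$. They are trivial at split primes.

**The real place.** Put $J(y)=j((1+iy)/2)$ if $h=d$, and $J(y)=j(iy)$ if $h=4d$. Then $J(y)=J(1/y)$, and $J$ is strictly monotone on $[1,\infty)$. We have $j=J(y_0)$ for some $y_0>1$ with $y_0^2\notin\mathbb Q$.

The real roots of $H_n$ correspond to the ambiguous form classes [Cox]. They are the $2^{\omega(n)}$ numbers $J(\sqrt d\,a^2/n)$ with $a\mid n$. Since their number is even, $z<0$ exactly when an odd number of $a$ satisfy $1/y_0<\sqrt d\,a^2/n<y_0$. This says that $\sum_{\rho\in R}N_\rho(n)$ is odd, where $R$ is the two-element set
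$$R=\big\{y_0\sqrt d,\ \max(y_0/\sqrt d,\ \sqrt d/y_0)\big\}.$$

**The prime $d$.** The roots of $H_n$ are supersingular modulo $d$, so $z$ is a $d$-adic unit.

Let $j_0\not\equiv1728$ be a root in $\overline{\mathbb Q}_d$. Some elliptic curve with invariant $j_0$ has good reduction over an extension $F$ of $\mathbb Q_d^{\rm ur}(j_0)$ of degree $1$ or $3$: take a quadratic twist of the standard model, whose discriminant is $j_0^2/(j_0-1728)^3$. Inertia acts trivially on its prime-to-$d$ torsion, so its endomorphisms are defined over $F$. Hence $\sqrt{-d}\in F$, and $j_0$ has even degree over $\mathbb Q_d^{\rm ur}$.

It follows that every root of $H_n\bmod d$ other than $1728$ has even multiplicity. As $\deg H_n$ is even, $H_n\bmod d$ is a square. Thus $(z,-d)_d=1$.

**Inert primes.** If $z<0$, there is therefore an inert prime $p$ with $\operatorname{ord}_pz$ odd. By Deuring's theorem $p\in\mathcal P$, so $p\nmid n$. Also $\log p\ll n\log^2n$, by the standard size bound for class polynomials [FM, Lemma 5].

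By class field theory, $H_n$ splits over the unramified quadratic extension of $\mathbb Q_p$. A pair of conjugate roots contributes an even amount to $\operatorname{ord}_pz$. So there is a root $j_0\in\mathbb Z_p$ with $j_0\equiv j\pmod p$.

Since $j\not\equiv0,1728$, there is a curve $E_0/\mathbb Q_p$ with invariant $j_0$ and the same good reduction as $E$. Frobenius negates its endomorphism $n\sqrt{-h}$, which therefore reduces to a vector $w\in L_p$ of degree $hn^2$. For $\ell\mid n$ this endomorphism does not kill $E_0[\ell]$, so $\ell\nmid w$.

This proves $(*)$, and the first assertion of Theorem 3 follows.

**The second assertion.** We may assume that $\mathcal P$ has at most $\log y$ elements up to $y$ for all large $y$. Let $T$ be large and put $Y=(\log T)^{12}$. Apply (B) to the lattices $L_p$ with $p\le Y$, excluding the prime factors of $M$ and the elements of $\mathcal P$ up to $Y^{C_0}$. We obtain $m=T^{o(1)}$ with $2^{\omega(m)}\le\log T$.

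Consider the numbers $n=mq'q$, where $q'\in(T,2T)$ and $q\in(\theta_1mq',\theta_2mq')$ are primes outside $\mathcal P$. Put $U=mT^2$. Then $q'q\ll U$, and there are $\gg U/\log^2T$ such $n$. By (A) and the argument above, each is captured by some $L_p$ with $p>Y$ and $\log p\le T^{2+o(1)}$.

By (C), $L_p$ captures $\ll(1+U/\sqrt p)\log T$ of them. Our assumption on $\mathcal P$ gives
$$\sum_{p\in\mathcal P,\ p>Y}p^{-1/2}\ll Y^{-1/3}=(\log T)^{-4}.$$
So $\gg U/\log^3T=T^{2-o(1)}$ distinct primes $p$ are needed. This proves Theorem 3. ∎

## 4. A reciprocity law for abelian surfaces

By the theorems of Weil and Torelli, a PPAS $B$ over a field $F$ of characteristic zero is one of the following: the polarized Jacobian of a unique smooth genus two curve $C/F$, a product of two elliptic curves, or the Weil restriction of an elliptic curve over a quadratic extension.

For $F$ local, define $d(B,F)\in\mathbb Z/2$ to be $1$ if $B$ is a Jacobian and $C$ has no $F$-rational divisor of odd degree, and $0$ otherwise. When $d=1$ we call $B$ *deficient*. We need two facts.

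First, for a finite extension $F'/F$,
$$d(B,F')=[F':F]\,d(B,F).\tag{1}$$
Indeed, by Lichtenbaum's theorem $C$ has a rational divisor *class* of degree one, and the obstruction in $\operatorname{Br}F$ to representing any such class by a rational divisor has invariant $d(B,F)/2$ [PS, §4 and proof of Theorem 11].

Second, over a number field $K$,
$$\sum_v d(B,K_v)\equiv\dim_{\mathbb F_2}\operatorname{Sha}(B/K)_{\rm nd}[2]\pmod 2.\tag{2}$$
Here "nd" denotes the quotient by the maximal divisible subgroup, so finiteness of Sha is not assumed. For Jacobians this is [PS, Theorem 8 and Corollary 12]. In the other two cases both sides vanish, because the Cassels–Tate pairing of an elliptic curve is alternating.

From now on $n>1$ is odd and squarefree. Let $\mathcal W_n$ be the set of maximal isotropic subgroups of $B[n]$. Its cardinality $\prod_{\ell\mid n}(\ell+1)(\ell^2+1)$ is even. For $W\in\mathcal W_n$, the quotient $B/W$ is a PPAS over the field of definition $F_W$ of $W$. For $F$ local, put
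$$\delta(B,F;n)=\sum_{W\in\mathcal W_n/\operatorname{Gal}(\overline F/F)}d(B/W,F_W)\in\mathbb Z/2.$$
By (1), $\delta$ is unchanged by extensions of $F$ of odd degree. We will repeatedly use the following evident rule.

> **Orbit rule.** If $d(B/W,F_W)=[F_W:F]\,\epsilon$ for all $W$ in a Galois stable set $\mathcal V$, then $\mathcal V$ contributes $\epsilon\cdot\#\mathcal V$ to $\delta$.

**Proposition 5.** *For a PPAS $B$ over a number field $K$, we have $\sum_v\delta(B,K_v;n)=0$.*

*Proof.* The sum equals $\sum_W\sum_wd(B/W,K_{W,w})$, where $W$ runs over global Galois orbits and $w$ over the places of $K_W$. An isogeny of odd degree preserves the $2$-primary part of Sha. By (2) and (1), the inner sum is therefore
$$\sum_wd(B,K_{W,w})=[K_W:K]\sum_vd(B,K_v).$$
The degrees $[K_W:K]$ add up to $\#\mathcal W_n$, which is even. ∎

## 5. Real places

Let $B/\mathbb R$ be a PPAS. Put $H=H_1(B(\mathbb C),\mathbb Z)$, with symplectic form $\langle\ ,\ \rangle$ and complex conjugation $\sigma$. The eigenlattices $H^\pm$ of $\sigma$ are Lagrangian. Let $u_\pm$ generate $\bigwedge^2H^\pm$, and let $\omega\neq0$ be an invariant $2$-form defined over $\mathbb R$. The periods $\omega(u_\pm)$ are real and nonzero. Put
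$$\xi(B)=|\omega(u_-)/\omega(u_+)|.$$
Real isogenies multiply $\xi$ by rational numbers.

**Lemma 6.** *If $A/\mathbb Q$ is a PPAS with $\xi(A)\in\mathbb Q$, then $a_p=0$ for a positive proportion of primes.*

*Proof.* For a suitable sign, $\omega$ kills the rational class $u_-\pm\xi u_+$, which is therefore a Hodge class. Through the polarization it defines an element $v\in\operatorname{End}(A_{\overline{\mathbb Q}})\otimes\mathbb Q$. This element maps $H^\pm_{\mathbb Q}$ isomorphically onto $H^\mp_{\mathbb Q}$, so it is invertible and anticommutes with $\sigma$.

The Galois elements that anticommute with $v$ thus form a nonempty open set, and they have trace zero on the Tate module. Apply Chebotarev's theorem. ∎

Call $B$ *definite* if $\sigma\ne1$ on $H/2H$ and $\langle x,\sigma x\rangle$ is even for all $x\in H$. This property is preserved by isogenies of odd degree. A product of real elliptic curves is never definite.

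The Jacobian of $y^2=f(x)$ is definite exactly when no Weierstrass point is real. To see this, identify $H/2H$ with the even sets $S$ of Weierstrass points modulo complementation. Then $\langle S,\sigma S\rangle\equiv\#(S\cap\sigma S)$.

**Lemma 7.** *Suppose that $\xi(B)\notin\mathbb Q$. If $B$ is definite, then $\delta(B,\mathbb R;n)\equiv N_\rho(n)$ with $\rho=\xi(B)^{-1/2}$. Otherwise $\delta(B,\mathbb R;n)=0$.*

*Proof.* We first show that $B$ is deficient if and only if it is definite and $\xi(B)>1$. A deficient curve has no real point, so we may assume that $B$ is definite. A Weil restriction has $\xi=1$. Hence $B$ is the Jacobian of a curve $C:y^2=f(x)$ with $f$ of constant sign, and it is deficient exactly when $f<0$.

Take $\omega=\frac{dx}y\wedge\frac{x\,dx}y$. Then
$$\int_{B(\mathbb R)}|\omega|=\tfrac14\#B[2](\mathbb R)\cdot|\omega(u_+)|.$$
Replacing $f$ by $-f$ preserves $\#B[2](\mathbb R)$ and exchanges $|\omega(u_+)|$ with $|\omega(u_-)|$.

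Compute the integral on $\operatorname{Sym}^2C$, which is birational to $B$. On pairs of conjugate points the density is $|x-\bar x|\,|f(x)|^{-1}|dx\wedge d\bar x|$, the same for $f$ and $-f$. Pairs of real points contribute a positive amount if $f>0$ and nothing if $f<0$. So $f<0$ exactly when $\xi(B)>1$, as claimed.

Only real $W$ contribute to $\delta$. Such a $W$ is $W^+\oplus W^-$, where $W^+$ is any subgroup of $B[n]^+$ and $W^-$ is its annihilator in $B[n]^-$. We have
$$\xi(B/W)=\xi(B)\,\#W^+/\#W^-.$$
For $\ell\mid n$, the $\ell$-part of $\#W^+/\#W^-$ takes the values $\ell^2,1,\ell^{-2}$ with multiplicities $1,\ell+1,1$. The ratios attained an odd number of times are therefore $(a^2/n)^2$ for $a\mid n$. The lemma follows. ∎

We reach a definite surface by isogenies of $2$-power degree. A *chain of length $s$* is a sequence of $s$ successive quotients by maximal isotropic subgroups of the $2$-torsion.

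**Lemma 8.** *For every PPAS $B/\mathbb R$ there is an $s\in\{0,1,2\}$ for which one of the following holds.*

- *Exactly one real chain of length $s$ ends in a definite surface.*
- *Exactly two do, and their end points have invariants $2\xi(B)$ and $\xi(B)/2$.*

*Proof.* If $B$ is definite, take $s=0$. In general, $B$ has a period matrix $\frac12Z+iY$, where $Z$ is either $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ or a diagonal matrix with entries in $\{0,1\}$ [GH, §9]. The first case is the definite one.

The assertion depends only on $(H,\langle\ ,\ \rangle,\sigma)$. We may therefore assume that $B$ is a product of real elliptic curves, each rectangular (period $iy$) or rhombic (period $(1+iy)/2$).

The quotient by $W\subset H/2H$ has lattice $H'=H+\frac12W$ and form $2\langle\ ,\ \rangle$. The function $x\mapsto2\langle x,\sigma x\rangle\bmod2$ is additive on $H'$ and vanishes on $H$.

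*Both factors rectangular.* Here $H=H^+\oplus H^-$. The function vanishes on $H'$ exactly when $W$ is totally singular for the split quadratic form $x_++x_-\mapsto\langle x_+,x_-\rangle \bmod 2$. There are six such planes. Five have the form $W^+\oplus W^-$ and give $\sigma=1$ on $H'/2H'$. The sixth is transverse to both $H^\pm/2H^\pm$. It gives a definite surface with the same $\xi$. Take $s=1$.

*Both factors rhombic.* The factors have bases $e,\sigma e$ and $e',\sigma e'$. There are three real $W$. One is the fixed plane of $\sigma$, whose quotient is a product. The others are spanned by $x,\sigma x$, with $x=e+e'$ or $x=e+\sigma e'$. For these,
$$2\langle x/2,\sigma x/2\rangle=\tfrac12\big(\langle e,\sigma e\rangle\pm\langle e',\sigma e'\rangle\big),$$
which is even for exactly one sign. That quotient is definite, since $(\sigma x-x)/2\notin H\supset2H'$. Take $s=1$.

*One factor of each kind.* Now $\sigma$ is a transvection modulo $2$, and the real $W$ are the three that contain its centre. All three quotients are products, so none is definite. The rhombic factor becomes rectangular with the same $y$. The rectangular factor acquires the period $2iy$, $iy/2$ or $(1+iy)/2$.

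So two quotients fall under the first case, with invariants $2\xi(B)$ and $\xi(B)/2$, and the third is again of mixed kind. Take $s=2$. ∎

## 6. Finite places

Let $F$ be a finite extension of $\mathbb Q_p$, where $p=2$ is allowed, and let $B/F$ be a semistable PPAS.

If $B$ is the Jacobian of $C$, then $C$ is semistable. Take the dual graph of its stable model, and give each edge a length equal to the thickness of its node. Subdividing into unit edges gives the dual graph $\Gamma$ of the minimal regular model. By [PS, Lemma 16],
$$d(B,F)=1\iff\text{every Frobenius orbit of vertices of }\Gamma\text{ has even length}.\tag{3}$$
(Compare the classification in [DDMM].)

If $B$ has toric rank one, there is a unique component of geometric genus one, so $d=0$. The same holds for every $B/W$. **Thus $\delta=0$ in toric rank one.**

### 6.1. Good reduction

Let $\bar B$ be the geometric special fibre and $\pi$ its Frobenius. If $\bar B$ is a polarized product $E_1\times E_2$, the decomposition is unique up to order. It determines the involution $v=(1,-1)$ up to sign. Let $t\le\infty$ be the supremum of the $i$ for which $(1+v)/2$ lifts modulo $\varpi^i$, where $\varpi$ is a uniformizer and we work over the completed maximal unramified extension. Then
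$$d(B,F)=1\iff \bar B\text{ is a polarized product},\ \ \pi v=-v\pi,\ \ t\text{ is finite and odd}.\tag{4}$$

If $B$ is not a Jacobian, then $t=\infty$ and (4) is clear. Otherwise a relative theta divisor is the stable model of $C$. If its special fibre is smooth, then $d=0$ by (3).

In the remaining case the special fibre is $E_1\cup E_2$. Its node has thickness at least $i$ exactly when, modulo $\varpi^i$, the theta divisor is a sum of two relative divisors lifting $E_1$ and $E_2$. This is equivalent to the lifting of the idempotent. So $\Gamma$ is a path of length $t$, and Frobenius reverses it exactly when $\pi v=-v\pi$. Now (3) gives (4).

If $B/W$ reduces to a polarized product, pull its involution back to $v_W\in\operatorname{End}(\bar B)\otimes\mathbb Q$. Then $v_W^2=1$ and $nv_W\in\operatorname{End}(\bar B)$.

**Lemma 9.** *If $p\nmid n$ and $\delta(B,F;n)\ne0$, then there is a deficient $B/W$ for which $v_W$ has denominator exactly $n$.*

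*Proof.* Partition the $W$ with product reduction according to the denominator $n'$ of $v_W$. Each part is Galois stable. We show that a part with $n'\ne n$ contributes zero.

Choose a prime $\ell\mid n/n'$. Write $W=W'\times W_\ell$, where $W'$ is the prime-to-$\ell$ part. Put $B'=B/W'$ and $F'=F_{W'}$.

Since $v_W$ is $\ell$-integral and $\ell$ is odd, the symmetric idempotent $(1+v_W)/2$ is an endomorphism of $\bar B'$. Hence $\bar B'=E_1\times E_2$ as a polarized surface, and $W_\ell$ is a product of lines in $E_1[\ell]$ and $E_2[\ell]$. Conversely, each of the $(\ell+1)^2$ products of lines gives the same $\pm v_W$. These subgroups form a Galois stable set over $F'$.

For each of them $F_W/F'$ is unramified. The isogeny $B'\to B/W$ and its dual are étale, and their kernels respect the decompositions. So the idempotent lifts to the same order on both surfaces. By (4) and (1),
$$d(B/W,F_W)=d(B',F_W)=[F_W:F']\,d(B',F').$$
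By the orbit rule, the contribution above $W'$ is $(\ell+1)^2d(B',F')=0$. ∎

Now let $\bar A$ be a PPAS over $\mathbb F_q$, with Frobenius $\pi$ having eigenvalues $\alpha,q/\alpha,\beta,q/\beta$. Write $\dagger$ for the Rosati involution, and put
$$L_k=\{w\in\operatorname{End}(\bar A_{\overline{\mathbb F}_q}):w^\dagger=w,\ \pi^kw=-w\pi^k\}.$$
Its elements are symmetric of trace zero. So $w\mapsto w^2$ is a positive definite $\mathbb Z$-valued quadratic form on $L_k$.

Let $\gamma$ be conjugation by $\pi$. On the five-dimensional space of symmetric trace zero endomorphisms of the Tate module, $\gamma$ has eigenvalues
$$1,\ \lambda_1^{\pm1},\ \lambda_2^{\pm1},\qquad\lambda_1=\alpha\beta/q,\quad\lambda_2=\alpha/\beta.$$
Direct calculation gives
$$(\operatorname{tr}\pi)^2/q=(2+\lambda_1+\lambda_1^{-1})(2+\lambda_2+\lambda_2^{-1}).\tag{5}$$

**Lemma 10.** *If $\bar A$ is not exceptional, there are at most two distinct nonzero lattices $L_k$. Each has rank two, and $\gamma$ acts on it as a rotation of order $2$, $4$ or $6$.*

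*Proof.* By Tate's theorem, $L_k$ spans the $(-1)$-eigenspace of $\gamma^k$. We have $\lambda_1^k=\lambda_2^k=-1$ exactly when $\pi^k$ has characteristic polynomial $(X^2-q^k)^2$, which is excluded.

So a nonzero $L_k$ is the saturated lattice belonging to one of the two pairs $\lambda_i^{\pm1}$. On it $\gamma$ is an integral isometry with a power equal to $-1$. ∎

### 6.2. Toric rank two

We use uniformization [FC, Chapters II and III]. We have $B=\operatorname{Hom}(X,\mathbb G_m)/X$, where $X\cong\mathbb Z^2$ is an unramified Galois module. The periods are given by an equivariant symmetric pairing $\mathbf q:X\times X\to\overline F^\times$. The form $b=\operatorname{ord}_F\circ\,\mathbf q$ is positive definite. Let $\varphi$ be the action of Frobenius on $X$.

For a Jacobian, $(X,b)$ is $H_1(\Gamma,\mathbb Z)$ with its length pairing [SGA7], and the action of Frobenius on $\Gamma$ is determined by $\varphi$. The graph has one of two shapes.

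- A *theta graph* consists of three paths joining two vertices. Then $(X,b)$ has no orthogonal basis.
- A *dumbbell* consists of two loops joined by a path of length $t\ge0$. The loops give an orthogonal basis $e_1,e_2$, unique up to order and signs.

For a dumbbell,
$$t=\operatorname{ord}_F(\mathbf q(e_1,e_2)-1).$$
Indeed, the formula of Manin and Drinfeld [MD] expresses $\mathbf q(e_1,e_2)$ as a product of cross-ratios, one for each orbit of pairs of lifts of the two loops to the universal cover. Two lifts at distance $i$ give a unit $u$ with $\operatorname{ord}_F(u-1)=i$. The least distance, $t$, occurs exactly once.

If $B$ is not a Jacobian, there is an orthogonal basis with $\mathbf q(e_1,e_2)=1$. We regard this as the case $t=\infty$.

Criterion (3) now gives three rules.

**(T1)** If $\varphi$ has odd order, then $d=0$. If an odd power of $\varphi$ is $-1$, then $d=1$ exactly when $\Gamma$ is a theta graph with three odd lengths. Equivalently, $b\bmod2$ is alternating and nondegenerate.

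**(T2)** If $\varphi$ exchanges the lines of an orthogonal basis $e_1,e_2$, then $d=1$ exactly when $\operatorname{ord}_F(\mathbf q(e_1,e_2)-1)$ is finite and odd.

**(T3)** Let $\varphi$ be a reflection, with primitive eigenvectors $x_\pm$, and put $b_\pm=b(x_\pm,x_\pm)$. If $x_\pm$ generate $X$, then $d=0$. Otherwise $\kappa=(b_--b_+)/4$ is an integer. If $\kappa=0$, then (T2) applies. If $\kappa\ne0$, then $d=1$ exactly when $\kappa$ is positive and odd.

To justify (T3), note that in the first case $\Gamma$ is a dumbbell whose loops are preserved. In the other cases $X$ has the basis $(x_+\pm x_-)/2$, which is orthogonal exactly when $\kappa=0$.

If $\kappa\neq0$, then $\Gamma$ is a theta graph. Frobenius exchanges two paths $P_1,P_2$ of length $l$ and preserves a third path $P_3$ of length $l'$. The eigenvectors are $P_1-P_2$ and $P_1+P_2-2P_3$, of norms $2l$ and $2l+4l'$. The two branch vertices are exchanged exactly when $P_1-P_2$ is fixed, that is, when $\kappa>0$. In that case $\kappa=l'$, and there is a fixed vertex exactly when $l'$ is even.

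**Lemma 11.** *There is an integer $M_B\geq1$ such that the following hold for $n$ prime to $M_B$.*

*(a) If $\varphi$ has order $4$, then $\delta(B,F;n)=0$ whenever $n$ has a prime factor $\ell\equiv3\pmod4$.*

*(b) Otherwise, either $\delta(B,F;n)$ is always $0$, or it is always congruent to $N_\rho(n)$ for a fixed $\rho\ne1$ with $\rho^2\in\mathbb Q$.*

*Proof.* Let $F_1/F$ be the unramified splitting field of $X$, with residue field $k_1$. Take $M_B$ divisible by $p\cdot\#k_1^\times$. Then $\mathcal O_{F_1}^\times$ is uniquely $n$-divisible.

*The quotients.* A point of $B[n]$ is represented by a pair $(y,u)$, where $y\in X$ and $u\in\operatorname{Hom}(X,\overline F^\times)$ satisfy $u^n=\mathbf q(y,\cdot)$. The Weil pairing of two such points is $u(y')/u'(y)$.

It follows that $\mathcal W_n$ is in equivariant bijection with the pairs $(X',\mathbf q')$, where $nX\subset X'\subset X$ and $\mathbf q'$ is a symmetric pairing on $X'$ with
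$$\mathbf q'(nx,y)=\mathbf q(x,y)\qquad(x\in X,\ y\in X').$$
Explicitly, $W=\{(y,u):y\in X',\ u|_{X'}=\mathbf q'(y,\cdot)\}$. The quotient $B/W$ is uniformized by $(X',\mathbf q')$.

Choose a symmetric pairing $\mathbf r$ on $X$ with $\mathbf r^n=\mathbf q$ that takes values in $\mathcal O_{F_1}^\times$ on the direct summand $\ker(b:\operatorname{Sym}^2X\to\mathbb Z)$. For a given $X'$, the pairings $\mathbf q'$ are the products $\mathbf r|_{X'}\cdot\zeta$, where $\zeta$ is a symmetric $\mu_n$-valued pairing on $X'/nX$. Their number is odd.

Let $e$ and $f$ be the ramification index and residue degree of $F_W/F$. Inertia acts on $B[n]$ through a group of odd order, so $e$ is odd. The data of $B/W$ over $F_W$ are
$$\big(X',\ (e/n)\,b,\ \varphi^f\big).$$
After tensoring with $\mathbb Z_2$, these agree with the data of $B$ over $F_W$, up to scaling $b$ by a unit.

*Rotations of order $1$, $2$, $3$ or $6$.* By (T1) and (1), we have $d(B/W,F_W)=[F_W:F]\,d(B,F)$ for every $W$. The orbit rule gives $\delta=0$.

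In the remaining cases $\varphi$ is a reflection or has order $4$. If $f$ is even, then $d(B/W,F_W)=0$ by (T1), because either $\varphi^f=1$, or $\varphi^f=-1$ and $(X,b)$ is a square lattice. So only $\varphi$-stable lattices $X'$ contribute. Write $\epsilon(X')$ for the contribution of such a lattice.

*Lattices of type (T2).* Suppose that $\varphi$ exchanges the lines of an orthogonal basis $e_1,e_2$ of $X'$. Put $r=\mathbf q(e_1,e_2)\in\mathcal O_{F_1}^\times$.

If $\zeta(e_1,e_2)\ne1$, then its reduction is not in $k_1$. Hence $\mathbf q'(e_1,e_2)\not\equiv1$, and $d=0$. The other $\mathbf q'$ are those with $\mathbf q'(e_1,e_2)\in F_1$. They form a Galois stable set of odd size, on which
$$\operatorname{ord}_F(\mathbf q'(e_1,e_2)-1)=\operatorname{ord}_F(r-1).$$
By (T2) and the orbit rule, $\epsilon(X')=1$ exactly when $\operatorname{ord}_F(r-1)$ is finite and odd. For $\ell\mid n$, replacing $r$ by $r^{\ell^2}$ does not change this valuation. Hence
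$$\epsilon(\ell X')=\epsilon(X')\qquad\text{whenever }\ell X'\supset nX.\tag{6}$$

*Order $4$.* Every stable $X'$ is of type (T2). If $\ell\mid n$ and $\ell\equiv3\pmod4$, then $X/\ell X$ has no stable line. The stable lattices therefore come in pairs $X',\ell X'$, and (6) proves (a).

*Reflections.* The stable $X'$ correspond to pairs $(a_+,a_-)$ of divisors of $n$, the primitive eigenvectors of $X'$ being $a_\pm x_\pm$. If $x_\pm$ generate $X$, then $a_\pm x_\pm$ generate $X'$, and $\delta=0$.

Otherwise the integer in (T3) for $B/W$ is
$$\kappa'=\frac{e\,(a_-^2b_--a_+^2b_+)}{4n}\equiv\kappa\pmod2.$$
If $\kappa=0$, only the lattices $X'=aX$ with $a\mid n$ can contribute, and they cancel by (6).

If $\kappa\ne0$, put $\rho=(b_+/b_-)^{1/2}$ and take $M_B$ divisible by $b_+b_-$. Then $\kappa'$ is never zero. By (T3) and the orbit rule,
$$\delta(B,F;n)\equiv\kappa\cdot\#\{(a_+,a_-):a_-/a_+>\rho\}.$$
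The ratios $a_-/a_+$ attained an odd number of times are the numbers $a^2/n$ with $a\mid n$. So $\delta\equiv\kappa N_\rho(n)$. ∎

## 7. Proof of Theorem 2

First note that if $\operatorname{tr}\pi_p^k=0$, then the characteristic polynomial of $\pi_p^{2k}$ is the square of a quadratic. The reduction is then ordinary or supersingular. In either case it is geometrically isogenous to the square of an elliptic curve, by Honda–Tate theory. It remains to count primes.

By Lemma 6 we may assume that $\xi(A)\notin\mathbb Q$. Choose $s$ as in Lemma 8, with $s=0$ in case (b), and put $h=4^s$. The Galois orbits of chains of length $s$ give finitely many PPAS $B_i$ over number fields $K_i$. Each comes with an isogeny $\psi_i:A\to B_i$ over $K_i$ that multiplies the polarization by $2^s$. By Proposition 5,
$$\sum_i\sum_v\delta(B_i,K_{i,v};n)=0.\tag{7}$$

For each $p$ fix an extension $F_p/\mathbb Q_p$ of odd degree that witnesses admissibility. For good $p$ we may take $F_p=\mathbb Q_p$, since an exceptional surface stays exceptional over extensions of odd degree. For $v\mid p$, some factor of $K_{i,v}\otimes_{\mathbb Q_p} F_p$ has odd degree over $K_{i,v}$. We compute the local term of (7) over that field, where $B_i$ is semistable.

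**The set $R$.** Let $M$ be divisible by $2h$, by the bad primes, and by all the integers $M_B$ that arise from Lemma 11. Complex places and places of toric rank one contribute nothing to (7).

For $n$ prime to $M$, the real places and the places covered by Lemma 11(b) contribute a sum of terms $N_\rho(n)$. Replace $\rho$ by $1/\rho$ where necessary and cancel equal pairs. The sum becomes $\sum_{\rho\in R}N_\rho(n)$ for a finite set $R\subset(1,\infty)$.

This set is nonempty. The real places of the $K_i$ correspond to the real chains. By Lemmas 7 and 8 they supply either one value $\rho>1$ or two distinct values, with $\rho^2$ irrational. The finite places supply only values with $\rho^2$ rational.

**The set $\mathcal P$.** Let $\mathcal P$ consist of the bad primes, together with the good primes $p$ such that some $B_i/W$, for some $n$ and some $W\in\mathcal W_n$, is deficient at a place above $p$.

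If $A$ has good reduction over $F_p$, attach to $p$ the nonzero lattices $L_k$ of that reduction. By admissibility and Lemma 10, these give at most two binary forms. Otherwise attach the form $h(x^2+y^2)$.

**Verification of $(*)$.** Let $n$ be as in $(*)$. By (7), some local term not included in $R$ is nonzero. The prime $p$ below it lies in $\mathcal P$, so $p\nmid n$.

Suppose the place is toric with $\varphi$ of order $4$. By Lemma 11(a), every prime factor of $n$ is $1$ modulo $4$. So $h(x^2+y^2)$ captures $n$.

Otherwise the reduction is good, and Lemma 9 gives a deficient $B_i/W$ for which $v_W$ has denominator $n$. Put
$$w=2^sn\,\psi_i^{-1}v_W\psi_i.$$
This is a symmetric endomorphism of the reduction of $A$, with $w^2=hn^2$, and no prime factor of $n$ divides it. By (4) it anticommutes with a power of Frobenius. So some $L_k$ captures $n$.

It remains to bound $p$, and we may assume that $p$ is good. The surface $B'=B_i/W$ is a Jacobian over a number field $K'$ of degree $\ll n^4$. Its stable Faltings height satisfies $h_F(B')\le h_F(A)+\log(2^sn)$ [Fa].

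Igusa's cusp form $\chi_{10}$, normalized to have integer coefficients, is an integral section of the tenth power of the Hodge line bundle [FC, Chapter V]. It has bounded Petersson norm, and in characteristic zero it vanishes exactly on the product locus [Ig]. It is therefore nonzero at $B'$, but by (4) it vanishes modulo a place of $K'$ above $p$. Computing the height with this section gives
$$\frac{\log p}{[K':\mathbb Q]}\le10\,h_F(B')+O(1).$$
Hence $\log p\ll n^5$, and $(*)$ holds.

**Conclusion.** By Proposition 4, $\mathcal P$ contains at least $\mathcal L(x)$ good primes up to $x$. For each of them, (4) shows that some $L_k$ is nonzero. By Lemma 10, one of $\pi_p,\pi_p^2,\pi_p^3$ anticommutes with the nonzero elements of that lattice. These elements are isogenies, so that power has trace zero. This proves (a).

In case (b) we have $s=0$. For a good $p\in\mathcal P$, the involution $v=v_W\in L_k\otimes\mathbb Q$ comes from an isogeny of odd degree. So $(1+v)/2$ is integral at $2$, and so is its Galois conjugate $(1+\gamma v)/2$. Hence $u=(v+\gamma v)/2$ is integral at $2$.

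If $\gamma$ had order $4$ or $6$ on $L_k$, then $u^2$ would be $1/2$ or $3/4$ respectively, which is impossible. So $\gamma v=-v$, and $a_p=0$. ∎

## 8. Proof of Theorem 1

### Admissibility

Since $\mu_3\not\subset\mathbb Q$, the rational subgroup $(\mathbb Z/3)^2$ is isotropic. We get an exact sequence
$$0\to(\mathbb Z/3)^2\to A[3]\to\mu_3^2\to0.\tag{8}$$

Let $p\ne3$. By (8), inertia acts on $A[3]$ through a $3$-group. Let $F$ be the fixed field of a Sylow $2$-subgroup of $\operatorname{Gal}(\mathbb Q_p(A[3])/\mathbb Q_p)$. Then $F$ has odd degree and $A[3]$ is unramified over $F$. By Raynaud's criterion [SGA7, 4.7], $A$ is semistable over $F$.

If the reduction is good, then $\pi^k$ has characteristic polynomial $(X-1)^2(X-q^k)^2$ modulo $3$. This is not congruent to $(X^2-q^k)^2$ for either value of $q^k$ modulo $3$. So $p$ is admissible.

At $3$ the surface is semistable by hypothesis. If the reduction is good, the rational $3$-torsion injects into it, because the formal group has no torsion over $\mathbb Z_3$. The reduction is then not supersingular. So $3$ is admissible too.

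### Vanishing of the trace

By Lemma 6 and Section 7, it suffices to show that $a_p=0$ for every good $p\ne3$ at which some $L_k$ is nonzero. At such a prime one of $\lambda_1,\lambda_2$, say $\lambda_1$, has order $2$, $4$ or $6$.

By (8), we have $\{\lambda_1,\lambda_2\}\equiv\{1,p\}$ modulo a prime above $3$. This excludes order $4$. If $\lambda_1$ has order $6$, then $\lambda_1\equiv-1$, so $\lambda_2\equiv1$. By (5),
$$a_p^2/p=3\,(2+\lambda_2+\lambda_2^{-1})$$
then has $3$-adic valuation exactly one, which is impossible. Hence $\lambda_1=-1$, and (5) gives $a_p=0$.

### Zariski density

The moduli space of PPAS with a symplectic isomorphism $A[3]\cong(\mathbb Z/3)^2\times\mu_3^2$ is smooth and birational to the Burkhardt quartic, which is rational over $\mathbb Q$ [BN].

The square of the Tate curve with parameter $3^{15}$ gives a $\mathbb Q_3$-point with unramified $5$-torsion. By Krasner's lemma, all nearby points have unramified $5$-torsion. They are therefore semistable, by Raynaud's criterion.

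The cover defined by a full level $2$ structure is geometrically connected, with group $\mathrm{Sp}_4(\mathbb F_2)\cong S_6$. Hilbert irreducibility with weak approximation [Ek] gives a Zariski dense set of rational points in this $3$-adic neighbourhood that are Jacobians of sextics with Galois group $S_6$. These have geometric endomorphism ring $\mathbb Z$ by Zarhin's theorem [Za], so they are generic.

### The example

The sextic $f$ of Theorem 1 satisfies
$$f=(3x^3-4x^2+6x+1)^2+4(x^2-x+1)^3=(3x^3-8x^2+2x-3)^2+4(x^2+x-1)^3.$$
The first expression shows that $f$ has no real root.

Modulo $7$,
$$f\equiv-(x+1)(x^5+x^3-x^2+5x+2),$$
and the quintic is irreducible. So the Galois group contains a $5$-cycle and has no fixed root. It is therefore doubly transitive.

Modulo $5$,
$$f\equiv x^2(x-1)(3x^3+2x^2+3x+3),$$
with the cubic irreducible, and $f(0)=5$. So inertia at $5$ acts as a transposition. The Galois group is thus $S_6$, and the Jacobian is generic.

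An identity $f=G^2+4P^3$ gives a rational point of order $3$, namely the class of $\{P=0,\ y=G\}$ minus the canonical class. Our two quadratics $P$ are not proportional, so the two points are independent.

Finally, $f$ has degree six modulo $3$ and $f''\equiv2\pmod3$. So $f$ has no triple root modulo $3$, and the curve is semistable at $3$. ∎
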